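# The orientation order of higher real K-theories at odd primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime and $E$ a Lubin–Tate theory of height $k(p-1)$ with a faithful action of $C_p$. We prove the conjecture of Bhattacharya and Chatham that the complex orientation order of $E^{hC_p}$ is exactly $p^k$. We also show that $E$ is $\mu_p$-orientable, which answers a question of Hahn, Senger and Wilson, and that $E^{hC_p}$ has minimal period $2p^{k+1}$.

## 1. Introduction

Let $p$ be an odd prime and $\Gamma$ a formal group of height $n=k(p-1)$ over a perfect field $\mathbb F$ of characteristic $p$. Let $G=\langle\zeta\rangle\subset\operatorname{Aut}_{\mathbb F}(\Gamma)$ have order $p$. By the Goerss–Hopkins–Miller theorem, $G$ acts on the Lubin–Tate spectrum $E=E(\mathbb F,\Gamma)$ by $\mathbb E_\infty$-maps.

The *orientation order* $\Theta(E^{hG})$ is the least $m>0$ such that $m\gamma$ is $E^{hG}$-orientable, where $\gamma$ is the tautological line bundle on $\mathbb{CP}^\infty$. Equivalently, it is the order of the class of $\gamma$ in $[\mathbb{CP}^\infty,BGL_1(E^{hG})]$.

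### Previous results

Bhattacharya and Chatham proved that $\Theta(E^{hG})$ divides $p^{p^k-1}$ and conjectured that it equals $p^k$ [BC, Main Theorem 1.6, Conjecture 1.13]. Chatham proved the case $k=1$ [Ch]. These are still the results recorded in August 2026 in [CHO].

At the prime 2, such questions are handled with Real orientations, by work of Kitchloo, Lorman and Wilson (see [BC, §1]) and Hahn and Shi [HS]. Periodicity theorems for all finite groups at 2 are proved in [D+].

Hahn, Senger and Wilson introduced $\mu_p$-orientations as an odd-primary substitute for Real orientations. They constructed one for the Honda formal group of height $p-1$ and asked which other Lubin–Tate theories admit one [HSW, Question 1].

### New results

**Theorem A.** *We have $\Theta(E^{hG})=p^k$, and the $p^k$-fold sum of every complex vector bundle is $E^{hG}$-orientable. The same holds for $E^{hH}$ whenever $H\subset\operatorname{Aut}_{\mathbb F}(\Gamma)$ is finite with Sylow subgroup $G$.*

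**Theorem B.** *For every $(\mathbb F,\Gamma,G)$ as above, $E$ is $\mu_p$-orientable.*

**Theorem C.** *The least positive degree of a unit in $\pi_*E^{hG}$ is $2p^{k+1}$.*

Along the way we determine the action of $G$ on $E_*$ (Theorem 4.2) and the whole Tate spectral sequence (Theorem 6.4). For $k=1$ these computations are due to Hopkins and Miller; see [Na]. For general $k$, the expected answer is due to Hill, Hopkins and Ravenel. Their calculation was sketched in 2007 assuming a conjecture of Hopkins about the action (see the account in [O, §1.2]), and announced again in [Ra]. I know of no published proof for general $k$. The preprint [O] treats $p=3$, $n=6$. The proofs here do not rely on these works.

### Method

We use the idea of Bhattacharya and Zou [BZ]: the obstruction to orientability is an additive class with values in an equivariant Picard spectrum, so it can be studied with transfers and the Burnside ring.

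Our obstruction vanishes nonequivariantly, so the Burnside element $p-[G]$ acts on it as multiplication by $p$. We show that this element vanishes in $\pi_0E^{hG}$. We then cut the chromatic tower of the Picard spectrum into $k$ blocks, each killed by a divided form of $p-[G]$. This gives the upper bound $p^k$. The lower bound comes from the Tate spectral sequence.

### Cited inputs

Write $L_j$ for chromatic localization, which is smashing, and $M_j$ for the fibre of $L_j\to L_{j-1}$.

* **(I1)** For $j\ge1$ there is a functor $\Phi_j$ from pointed spaces to spectra with $\Phi_j\Omega^\infty\simeq L_{K(j)}$ (Bousfield and Kuhn; see [Ku]).
* **(I2)** There is a natural equivalence $M_j\simeq M_jL_{K(j)}$ [HoS, §6]. For $1\le j\le n$, we have $\pi_*L_{K(j)}E=(v_j^{-1}E_*)^\wedge_{(p,v_1,\dots,v_{j-1})}$ [Ho].
* **(I3)** For an $L_n$-local $\mathbb E_\infty$-ring $R$, the fibre of $gl_1R\to L_ngl_1R$ has no homotopy above degree $n$ [AHR, Theorem 4.11]; see also [BCSY, §7].

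## 2. Notation

All $G$-spaces and $G$-spectra are Borel, meaning functors on $BG$. Thus a $G$-map is an equivalence if its underlying map is. We write $[-,-]^G$ for equivariant homotopy classes, $\operatorname{tr}$ for the transfer, and $[G]=\operatorname{tr}(1)$. The symbol $\doteq$ means equality up to a factor in $\mathbb F_p^\times$.

Write $E_*=W[[u_1,\dots,u_{n-1}]][u^{\pm1}]$, with $W=W(\mathbb F)$ and $|u|=2$. Let $\mathfrak m$ be its maximal homogeneous ideal. The group $G$ acts $W$-linearly, and it acts trivially on $E_*/\mathfrak m$. Put
$$\operatorname{Tr}c=\sum_j\zeta^jc,\qquad \operatorname{Nm}c=\prod_j\zeta^jc,\qquad I=(\zeta c-c: c\in E_*)\subset\mathfrak m,\qquad R=E_*/I.$$
For any commutative $G$-ring $C$, the map $\operatorname{Nm}\colon C\to\hat H^0(G;C)$ is a ring homomorphism that kills every $\zeta c-c$. An element $c$ of trace zero has a class $[c]\in\hat H^{-1}$.

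Let $\lambda$ be a faithful complex character of $G$, with Euler class $\beta\in H^2(G;\mathbb Z)$. Let $\rho=\mathbb C[G]$.

**Norms.** The ring $E^{\wedge p}$ with its cyclic action is the free $G$-object on $E$ among $\mathbb E_\infty$-rings. So there is an equivariant ring map $E^{\wedge p}\to E$ given by $\zeta^j$ on the $j$th factor. For a space $U$ and $c\in E_{2q}U$, this gives a $G$-map
$$N(c)\colon S^{q\rho}\to E\wedge (U^p)_+$$
with underlying class $c\times\zeta c\times\dots\times\zeta^{p-1}c$.

Suppose $U$ is a point. Then $N(c)$ is invertible if $c$ is. Also $N(\zeta c)=N(c)$, because cyclic rotation of $S^{q\rho}$ is equivariantly homotopic to the identity. Expanding the smash power of a wedge gives
$$N\Big(\sum_i c_i\Big)=\sum_iN(c_i)+\operatorname{tr}\Big(\sum_f\prod_j\zeta^jc_{f(j)}\Big),\tag{1}$$
where $f$ runs over representatives of the rotation orbits of nonconstant functions on $\mathbb Z/p$.

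**Lattices.** Let $A\subset\mathbb Z[G]$ be the augmentation ideal, and let
$$V=A^*=\mathbb Z\{z_0,\dots,z_{p-1}\}/(\textstyle\sum z_j),\qquad \zeta z_j=z_{j+1}.$$
For any $G$-module $M$, there is an exact sequence $0\to M\to\mathbb Z[G]\otimes M\to V\otimes M\to0$. It shows that multiplication by $[z_0]$ is an isomorphism
$$\hat H^s(G;M)\cong\hat H^{s-1}(G;V\otimes M).\tag{2}$$
Put $\mathcal S=\operatorname{Sym}(V\otimes\mathbb Z_p)$ and $y=z_0\cdots z_{p-1}$. The following lemma is classical [AF].

**Lemma 2.1.** *For $d\ge2$, the module $(\mathcal S/y)_d$ is free over $\mathbb Z_p[G]$. Hence $\mathcal S$ is the direct sum of a free module and the modules $y^j\mathcal S_0$ and $y^j\mathcal S_1$ for $j\ge0$.*

*Proof.* Let $C=\mathbb Z_p[z_0,\dots,z_{p-1}]/(y)$. In positive degrees, $G$ permutes its monomial basis freely. Multiplication by $\sum z_j$ is injective on $C/p$. So for $d\ge2$, the cokernel $(\mathcal S/y)_d$ of $C_{d-1}\to C_d$ is torsion-free and cohomologically trivial, hence free. The sequences $0\to y\mathcal S_{d-p}\to\mathcal S_d\to(\mathcal S/y)_d\to0$ therefore split. ∎

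## 3. The $\mu_p$-orientation

Let $X=(\mathbb{CP}^\infty)^p=K(\mathbb Z[G],2)$, with tautological bundles $\gamma_0,\dots,\gamma_{p-1}$. Let $B=K(A,2)$ be the fibre of the multiplication $X\to\mathbb{CP}^\infty$.

Let $Y$ be the cofibre of $G_+\to S^0$, and put $D=\Sigma Y$. The underlying space of $D$ is a wedge of 2-spheres with $\pi_2D=A$, so there is a canonical $G$-map $D\to B$. A *$\mu_p$-orientation* [HSW] is a $G$-map
$$\omega\colon\Sigma^\infty B\to E\wedge D$$
extending the unit on $D$.

Let $\delta\colon X\to B$ classify $(\gamma_{j+1}\otimes\gamma_j^{-1})_j$. The fibre sequence $\mathbb{CP}^\infty\xrightarrow{\rm diag}X\xrightarrow{\delta}B$ realizes an exact sequence $0\to\mathbb Z\to\mathbb Z[G]\to A\to0$.

Choose a complex orientation $x$ of $E$, with formal group law $F$. Put $x_0=x(\gamma_0)$ and $x_j=\zeta^jx_0$, indexing the factors so that $x_j$ comes from the $j$th one. Then $E^*X=E^*[[x_0,\dots,x_{p-1}]]$.

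Write $z_j$ for the restriction of $x_j$ to $B$, and $y=\prod z_j$. The associated graded ring of $E^*B$ for the ideal $(z_0,\dots,z_{p-1})$ is $E^*\otimes\mathcal S$. The ring $E^*D$ is the quotient of $E^*B$ by the square of this ideal.

Let $\kappa\colon E^*X\to E^*[[T]]$ send every $x_j$ to $T$. This map is equivariant if $G$ fixes $T$. Define a power series $g$ by $x=g(\zeta x)$, and put
$$\theta(T)=\kappa\delta^*z_0=g(T)-_FT.$$
Over $R$, the series $g$ is a strict automorphism of $F$ with $g^p=1$, and $\theta=g-1$ in $\operatorname{End}(F)$. Recall that the leading term of a nonzero homomorphism of formal group laws over an $\mathbb F_p$-algebra has $p$-power degree.

**Lemma 3.1.** *Suppose that, over some graded $R$-algebra, the leading term of $\theta$ is a unit times $T^{p^j}$. Then the leading term of $[p]_F(T)$ is a unit times $T^{p^{j(p-1)}}$. In particular, $\theta$ has order exactly $p^k$ modulo $\mathfrak m$.*

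*Proof.* We have $(1+g+\dots+g^{p-1})\circ\theta=0$. Comparing leading terms gives $1+g+\dots+g^{p-1}=0$. So the ring of $p$th cyclotomic integers acts on $F$, and in that ring $p$ is a unit times $(g-1)^{p-1}$. This proves the first statement. Modulo $\mathfrak m$, the automorphism $g$ is $\zeta^{\pm1}\ne1$ and $F$ has height $k(p-1)$, which gives the second. ∎

Let $\ell_q\in E_{2q}\mathbb{CP}^q$ be the basis element dual to $x^q$.

**Proof of Theorem B.** We first work modulo $\mathfrak m$, where $u$ is invariant and may be set equal to 1. Let $\mathcal O=E^0B/\mathfrak m$, with maximal ideal $\mathfrak n$. Let $\mu\colon X\times D\to B$ be the sum of $\delta$ and the canonical map. It gives an equivariant ring map
$$\phi=(\kappa\otimes1)\mu^*\colon\mathcal O\to\mathbb F[[T]]\otimes\mathcal O/\mathfrak n^2.$$
Modulo $T$, this is the projection $\mathcal O\to\mathcal O/\mathfrak n^2$.

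Write $\phi(z_0)=\theta+r$ with $r\in\mathbb F[[T]]\otimes V$. The trace vanishes on $V$, so
$$\phi(y)=\prod_j(\theta+\zeta^jr)=\theta^p+\theta^{p-1}\operatorname{Tr}r=\theta^p.$$
This series has order $p^{k+1}$. Let $\phi_j\colon\mathcal O\to\mathcal O/\mathfrak n^2$ be the coefficient of $T^{jp^{k+1}}$ in $\phi$. Then $\phi_j$ kills $y^{j+1}\mathcal O$. On $y^j\mathcal O/y^{j+1}\mathcal O\cong\mathcal O/y$, it is a nonzero multiple of the projection.

Taking continuous duals gives a map of $\mathbb F[G]$-modules
$$\sum_j\phi_j^\vee\colon\bigoplus_{j\ge0}E_0D/\mathfrak m\longrightarrow E_0B/\mathfrak m,\tag{3}$$
where homology is unreduced. Filter the target by the duals of the rings $\mathcal O/y^{j}$. The preceding paragraph shows that (3) is injective. It also shows that the cokernel has an exhaustive increasing filtration with quotients $(\mathfrak n^2/y\mathcal O)^\vee$. These quotients are free by Lemma 2.1. So the image of (3) has a free complement.

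We now realize this decomposition. The map $\phi_j^\vee$ is $\mu_*(e_j\times-)$, where $e_j$ is the sum of the basis elements dual to the monomials of degree $jp^{k+1}$ in the $x_i$. Exactly one of those monomials is invariant. Hence $e_j$ is realized by a $G$-map $S^{jp^k\rho}\to E\wedge X_+$, namely $N(\ell_{jp^k})$ plus a transfer. For $j=0$ we use the base point. Lifting a basis of the free complement, we obtain an equivariant $E$-module map
$$\Psi\colon\ \bigvee_{j\ge0}E\wedge S^{jp^k\rho}\wedge D_+\ \vee\ \bigvee E\wedge G_+\longrightarrow E\wedge B_+.$$

Both underlying modules are free on even generators, and $\Psi$ is an isomorphism modulo $\mathfrak m$. Since $E_*$ is complete, $\Psi$ induces an equivalence on spectra of $E$-module maps into $E$, and hence into $E\wedge D$. So the projection from the source onto the summand $E\wedge D$ at $j=0$ extends equivariantly over $E\wedge B_+$. This extension gives $\omega$. ∎

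## 4. The coefficient ring

The orientation $\omega$ gives an equivariant section of $\tilde E^*B\to\tilde E^*D$. Let $\tilde z\in\tilde E^2B$ be the image of $z_0$ under this section. Then
$$\operatorname{Tr}\tilde z=0,\qquad \tilde z\equiv z_0\pmod{(z_0,\dots,z_{p-1})^2}.$$
For $i\ge1$, define
$$s_i=\text{the coefficient of }(x_0\cdots x_{p-1})^{p^{i-1}}\text{ in }\delta^*\tilde z\ \in E_{2p^i-2}.$$

The equation $\operatorname{Tr}\delta^*\tilde z=0$ has two consequences. First, $\operatorname{Tr}s_i=0$. Second, the coefficients of $\delta^*\tilde z$ along any free orbit of monomials sum to an element of $I$. Therefore, over $R$,
$$s_i\text{ is the coefficient of }T^{p^i}\text{ in }\kappa\delta^*\tilde z=\theta+O(\theta^2).\tag{4}$$

**Lemma 4.1.**

(a) *The element $s_k$ is a unit, $p\in I$, and $I+(s_1,\dots,s_{k-1})=\mathfrak m$.*

(b) *If $1\le j\le n$ and $p-1$ does not divide $j$, then $1$ is a trace in $\pi_0L_{K(j)}E$.*

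*Proof.* (a) By (4) and Lemma 3.1, $s_k$ is a unit and $s_i\in\mathfrak m$ for $i<k$. Since $0=\operatorname{Tr}s_k\equiv ps_k$ modulo $I$, we have $p\in I$.

Over the $\mathbb F_p$-algebra $R/(s_1,\dots,s_{k-1})$, the endomorphism $\theta$ has no linear term. By (4), its leading term is $s_kT^{p^k}$. Lemma 3.1 shows that $v_1,\dots,v_{n-1}$ vanish in this ring, which proves (a).

(b) Put $C=\pi_*L_{K(j)}E$. If $IC\ne C$, then $C/IC$ maps to a graded field. By (I2), this field has characteristic $p$ and $F$ has height $j$ over it. Also $\theta\ne0$ there, because $s_k$ is a unit. This contradicts Lemma 3.1, so $IC=C$. The ring homomorphism $\operatorname{Nm}\colon C\to\hat H^0(G;C)$ kills $IC$, so its target is zero. ∎

Put $\sigma_i=s_i\operatorname{Nm}(u)^{-p^{i-1}}\in E_{-2}$. These elements also have trace zero. Let
$$P=W\otimes\mathcal S^{\otimes k}[y_k^{-1}],$$
with generators in degree $-2$, where $y_i$ denotes $y$ in the $i$th factor. Sending $z_j$ in the $i$th factor to $\zeta^j\sigma_i$ defines an equivariant ring map $P\to E_*$. We also write $\sigma_i$ for the corresponding generator of $P$.

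Define a ring map $\varphi\colon R\to\hat H^*(G;E_*)$ and classes $\eta_i$ by
$$\varphi(c)=\operatorname{Nm}(c)\,\beta^{(p-1)j}\quad(c\in E_{2j}),\qquad \eta_i=[s_i]\,\beta^{(p-1)p^{i-1}}.$$

**Theorem 4.2.** *The ring $E_*$ is equivariantly the degreewise completion of $P$ at the ideal $\mathfrak p=\ker(P_0\to\mathbb F)$. Moreover*
$$R=\mathbb F[[\sigma_1/\sigma_k,\dots,\sigma_{k-1}/\sigma_k]][\sigma_k^{\pm1}],$$
*the map $\varphi$ is injective, and*
$$\hat H^*(G;E_*)=\varphi(R)[\beta^{\pm1}]\otimes\Lambda(\eta_1,\dots,\eta_k).$$

*Proof.* The degree-zero part of $E_*/(\mathfrak p,\mathfrak m^2)$ is $\mathbb F\oplus U$ with $U^2=0$. In this quotient, $\sigma_k$ is an invariant unit and $\sigma_i=0$ for $i<k$. So Lemma 4.1(a) gives $U=(\zeta-1)U$. Since $\zeta-1$ is nilpotent on $U$, we get $U=0$.

Thus $(P_0)^\wedge_{\mathfrak p}\to E_0$ is surjective. Both rings are regular local of dimension $n$, so the map is an isomorphism. This proves the first assertion. The description of $R$ follows by setting $\zeta^j\sigma_i=\sigma_i$.

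By Lemma 2.1 and (2),
$$\hat H^*(G;P)=\mathbb F[y_1,\dots,y_{k-1},y_k^{\pm1},\beta^{\pm1}]\otimes\Lambda([\sigma_1],\dots,[\sigma_k]).$$
The ring $P_0$ is finite over the noetherian ring $P_0^G$. The invariant prime $\mathfrak p$ is the only prime over $\mathfrak p^G$. So completion is a flat base change over $P_0^G$, and it commutes with Tate cohomology.

Modulo nilpotents, $\hat H^0(G;P_0)$ is the polynomial ring on the $y_i/y_k$ for $i<k$. The effect of the base change is therefore to complete at these elements. Finally, $\mathbb F$ is perfect and $y_i=\operatorname{Nm}\sigma_i$, so $\operatorname{Nm}$ identifies $R$ with $\mathbb F[[y_1/y_k,\dots,y_{k-1}/y_k]][y_k^{\pm1}]$. ∎

## 5. The Picard spectrum and the upper bound

Put $\epsilon=p-[G]\in[S^0,S^0]^G$.

**Lemma 5.1.** *The image of $\epsilon$ in $\pi_0E^{hG}$ is zero.*

*Proof.* Apply (1) to the equation $\sum_j\zeta^js_k=0$. We get
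$$0=pN(s_k)+\operatorname{tr}(m),$$
where $m\in\mathcal S_p$ is evaluated at $z_j=\zeta^js_k$. The same expansion in $\mathcal S$ gives $py+\operatorname{Tr}m=0$, that is, $\operatorname{Tr}(y+m)=0$.

By Lemma 2.1, $\hat H^{-1}(G;\mathcal S_p)=0$. So $y+m\in(\zeta-1)\mathcal S_p$, and therefore
$$\operatorname{tr}(m)=-\operatorname{tr}(\operatorname{Nm}s_k)=-[G]N(s_k).$$
Thus $\epsilon N(s_k)=0$. The class $N(s_k)$ is invertible. ∎

Let $a\colon S^0\to Y$ be the inclusion, and write $Y^m$ and $a^m$ for smash powers. The complex $Y^m$ is obtained from $S^0$ by attaching free cells of dimensions $1,\dots,m$. Its underlying space is a wedge of $m$-spheres.

Say that a $G$-map $f$ *kills* a $G$-spectrum $M$ if $f\wedge M$ is equivariantly null. We use the following observation.

> $(*)$ Let $M'\to M\to M''$ be a cofibre sequence. If $f$ kills $M''$ and $f'$ kills $M'$, then the composite $f'f$ kills $M$.

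Indeed, $f\wedge M$ lifts to the smash product of the target of $f$ with $M'$.

**Lemma 5.2.**

(a) *There is a $G$-map $\alpha\colon Y^{2p-3}\to S^0_{(p)}$ with $\alpha a^{2p-3}=\epsilon$ that kills every equivariant $E$-module.*

(b) *If $1\le j\le n$ and $p-1$ does not divide $j$, then $a$ kills every equivariant $L_{K(j)}E$-module.*

*Proof.* (a) The underlying degree of $\epsilon$ is zero, and $\pi_iS^0_{(p)}=0$ for $0<i<2p-3$. So $\epsilon$ extends over all the free cells to a map $\alpha$. It suffices to show that $\alpha$ becomes null in $E$.

Let $E'$ be the homotopy fixed points of $E$ under the central subgroup $\mathbb F_p^\times\subset\mathbb Z_p^\times\subset\operatorname{Aut}(\Gamma)$. It is an equivariant retract of $E$, and the unit factors through it. Its homotopy lies in degrees divisible by $2p-2$.

By Lemma 5.1, the composite $Y^{2p-3}\to S^0_{(p)}\to E'$ factors through $Y^{2p-3}/S^0$. That quotient has only free cells, in dimensions $1,\dots,2p-3$, and $E'$ has no homotopy in these degrees. So the composite is null.

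(b) By Lemma 4.1(b), some transfer in $\pi_0(L_{K(j)}E)^{hG}$ has underlying class 1, and is therefore a unit. Transfers form an ideal, so 1 is a transfer. This means that the unit lifts to $G_+\wedge L_{K(j)}E$. Its image in $Y\wedge L_{K(j)}E$ is then null. ∎

Let $\mathbf b=\tau_{\ge2}\operatorname{pic}(E)=\Sigma\tau_{\ge1}gl_1E$. This is a $p$-local $G$-spectrum.

**Theorem 5.3.** *Let $U$ be a $G$-spectrum whose underlying homotopy vanishes below degree 2. If $w\in[U,\mathbf b]^G$ is nonequivariantly null, then $p^kw=0$.*

*Proof.* **The layers.** Subtracting 1 gives an equivariant equivalence between the pointed spaces underlying $\tau_{\ge1}gl_1E$ and $\tau_{\ge1}E$. As in the construction of Rezk's logarithm [Re], (I1) and (I2) then give equivariant equivalences
$$M_j\mathbf b\simeq\Sigma M_jS^0\wedge L_{K(j)}E\qquad(1\le j\le n).$$
By Lemma 5.2, $\alpha$ kills every layer $M_j\mathbf b$, and $a$ kills those for which $p-1$ does not divide $j$.

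**The blocks.** Define
$$\chi\colon Y^{p-1}\xrightarrow{1\wedge a^{p-2}}Y^{2p-3}\xrightarrow{\ \alpha\ }S^0_{(p)},$$
so that $\chi a^{p-1}=\epsilon$. For $1\le i\le k$, let $C_i$ be the fibre of $L_{i(p-1)}\mathbf b\to L_{(i-1)(p-1)}\mathbf b$.

The cofibre of $M_{i(p-1)}\mathbf b\to C_i$ is built from $p-2$ layers that are killed by $a$. By $(*)$, the map $\chi$ kills $C_i$. Applying $(*)$ again, the map $\chi^{\wedge k}\colon Y^n\to S^0_{(p)}$ kills the fibre $C$ of $L_n\mathbf b\to L_0\mathbf b$.

**The conclusion.** Forgetting equivariance is injective on maps into a rational $G$-spectrum. So $w$ vanishes in $L_0\mathbf b$, and its image in $L_n\mathbf b$ lifts to $C$. It follows that
$$\chi^{\wedge k}\wedge w\colon Y^n\wedge U\to\mathbf b$$
lifts to the fibre of $\mathbf b\to L_n\mathbf b$.

By (I3), this fibre has no homotopy above degree $n+1$. Here, replacing $\Sigma gl_1E$ by its cover $\mathbf b$ changes the fibre only in degrees at most 1. On the other hand, $Y^n\wedge U$ has no homotopy below degree $n+2$. Hence $\chi^{\wedge k}\wedge w=0$.

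Precomposing with $a^n$ gives $\epsilon^kw=0$. Finally, $[G]w$ is the transfer of the underlying class of $w$, which is zero. So $\epsilon^kw=p^kw$. ∎

**Corollary 5.4.** *The $p^k$-fold sum of every complex vector bundle is $E^{hG}$-orientable.*

*Proof.* The functor $GL_1$ preserves limits. So for a simply connected pointed space $U$ with trivial action,
$$[U,BGL_1(E^{hG})]\cong[\Sigma^\infty U,\mathbf b]^G.\tag{5}$$
Take $U=BU$, and let $w$ be the orientation obstruction of the universal bundle. It is nonequivariantly null because $E$ is complex orientable. Apply Theorem 5.3. ∎

## 6. The Tate spectral sequence

The spectra $\mathcal T^t=(\tau_{\ge t}E)^{tG}$ form a filtered $\mathbb E_\infty$-ring. Its spectral sequence is multiplicative, with
$$\mathcal E_2^{s,t}=\pi_{t-s}\operatorname{gr}^t\mathcal T=\hat H^s(G;E_t),\qquad d_r\colon\mathcal E_r^{s,t}\to\mathcal E_r^{s+r,t+r-1}.$$
We will not need convergence.

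The inclusions of fixed points $S^{2q}\to S^{q\rho}$ and $S^1\to D$ have cofibres built from finitely many free cells. They therefore induce equivalences on Tate constructions after smashing with any $G$-spectrum. For $c\in E_{2j}$, the map $N(c)$ lifts to $\tau_{\ge2pj}E$. It thus gives a class in $\pi_{2j}\mathcal T^{2pj}$ with leading term $\pm\varphi(c)$. So **every element of $\varphi(R)$ is a permanent cycle**.

Say that $b\in\mathcal E_2^{s,t}$ *transgresses* to $c\in\mathcal E_2^{s+r,t+r-1}$ if $b$ lifts to a class in $\pi_*(\mathcal T^t/\mathcal T^{t+r-1})$ whose boundary in $\pi_*\mathcal T^{t+r-1}$ has leading term $c$. In that case $b$ survives to $\mathcal E_r$, the class $c$ is a permanent cycle, and $d_rb=c$.

**Lemma 6.1.** *Let $M'\to M\to M''$ be a cofibre sequence of $G$-spectra. Suppose that $v'\in\pi_m(M')^{hG}$ and $\tilde v\in\pi_mM_{hG}$ have the same image in $\pi_mM^{hG}$. Then there is a class in $\pi_{m+1}(M'')^{tG}$ whose boundaries in $\pi_m(M')^{tG}$ and $\pi_m(M'')_{hG}$ are, up to sign, the images of $v'$ and $\tilde v$.*

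*Proof.* The pair lifts to the pullback of $(M')^{hG}\to M^{hG}\leftarrow M_{hG}$. The quotient of this pullback by $(M')_{hG}$ is the fibre of $(M')^{tG}\to M^{tG}$. It is also the fibre of $(M'')_{hG}\to(M'')^{hG}$. Both fibres are $\Sigma^{-1}(M'')^{tG}$. ∎

The next argument follows the principle behind the slice differentials theorem of [HHR]: a class that vanishes on fixed points must be hit by a differential. Here an explicit nullhomotopy identifies the source.

**Proposition 6.2.** *Let $i\ge1$ and $q=p^{i-1}$. Then $\beta^{-q}$ transgresses to $\eta_i$, up to a factor in $\mathbb F_p^\times$.*

*Proof.* Put $d=2pq-2$, $e=\tau_{\ge0}E$ and $Z=S^{-q\rho}\wedge D$. The underlying spectrum of $Z$ is a wedge of $(-d)$-spheres with homology $A$. Naturally in $M$, we have
$$(M\wedge Z)^{tG}\simeq\Sigma^{1-2q}M^{tG}.\tag{6}$$

**Step 1: construction.** By connectivity, $\omega$ lifts to $e\wedge D$. Its reduction to $HE_0\wedge D$ is determined by its effect on $\pi_2$. So that reduction comes from the fundamental class $B\to\Sigma^2HA=H\mathbb Z\wedge D$.

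Let $X_q=(\mathbb{CP}^q)^p$, and let $Q=X_q/\mathbb{CP}^q$ be the quotient by the diagonal. The restriction of $\delta$ to $X_q$ factors canonically through $Q$. Consider the composite
$$S^{q\rho}\xrightarrow{N(\ell_q)}e\wedge X_{q+}\to e\wedge Q\to e\wedge B\xrightarrow{\ \omega\ }e\wedge D,$$
regarded as a class $v\in\pi_0(e\wedge Z)^{hG}$.

The pointed complex $Q$ is finite and free. Hence homotopy orbits and homotopy fixed points agree on $S^{-q\rho}\wedge e\wedge Q$. This gives a preferred lift $\tilde v\in\pi_0(e\wedge Z)_{hG}$ of $v$. By connectivity, $v$ also lifts to a class $v'\in\pi_0(\tau_{\ge d}E\wedge Z)^{hG}$.

Lemma 6.1 and (6) now give a class
$$b\in\pi_{2q}(\mathcal T^0/\mathcal T^d)$$
whose boundary is, up to sign, the image of $v'$. It remains to identify the leading terms of $v'$ and $b$.

**Step 2: the target.** The underlying class of $v'$ lies in $E_d\otimes A=\operatorname{Hom}(V,E_d)$. It sends $z_0$ to $\langle N(\ell_q),\delta^*\tilde z\rangle=s_i$. So it is the image of $\mathrm{id}_V$ under the map $V\to E_d$ given by $z_0\mapsto s_i$.

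The identity is nonzero in $\hat H^0(G;V\otimes A)$, because $V$ has nonzero Tate cohomology. By naturality of (6), the leading term of $v'$ is the image of a generator of $\hat H^{d-2q+1}(G;V)$. This image is $\doteq\eta_i$.

**Step 3: the source.** The leading term of $b$ lies in
$$\hat H^{-2q}(G;E_0)\cong\pi_1(HE_0\wedge Z)^{tG}\cong\pi_0(HE_0\wedge Z)_{hG}.$$
Up to sign, it is the image of $\tilde v$. That image comes from the integral class
$$\bar v\in\pi_0(H\mathbb Z\wedge Z)_{hG}=H_d(G;A)\cong\mathbb Z/p$$
obtained by the same construction from the fundamental classes of $X_q$ and $B$. So it suffices to show that $\bar v\ne0$.

There is a map of cofibre sequences
$$\begin{array}{ccccc}
H\mathbb Z\wedge\mathbb{CP}^q_+&\to&H\mathbb Z\wedge X_{q+}&\to&H\mathbb Z\wedge Q\\
\downarrow{\scriptstyle h}&&\downarrow&&\downarrow\\
\Sigma^2H\mathbb Z&\to&\Sigma^2H\mathbb Z[G]&\to&\Sigma^2HA,
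\end{array}$$
where $h$ generates $H^2(\mathbb{CP}^q)$. Let $\nu$ be the normal bundle of the diagonal. By the self-intersection formula, the unique Tate homology class of $\mathbb{CP}^q$ that pushes forward to $[X_q]$ is $[\mathbb{CP}^q]\cap\operatorname{eu}(\nu)^{-1}$.

Apply Lemma 6.1 to the top row, rotated once. It shows that the boundary of $\bar v$ in $H_{d-1}(G;\mathbb Z)=\hat H^{-d}(G;\mathbb Z)$ is
$$\pm\int_{\mathbb{CP}^q}h\cdot\operatorname{eu}(\nu)^{-1}.$$
Since $\nu=T\mathbb{CP}^q\otimes(\rho-1)$, we have, modulo $p$,
$$\operatorname{eu}(\nu)=\prod_{j=1}^{p-1}\frac{(h+j\beta)^{q+1}}{j\beta}=\pm\beta^{q(p-1)}\big(1-(h/\beta)^{p-1}\big)^{q+1}.$$

So we need the coefficient of $\xi^{q-1}$ in $(1-\xi^{p-1})^{-q-1}$. As $q$ is a power of $p$, we have $(1-\xi^{p-1})^{-q}\equiv1$ modulo $(p,\xi^q)$. As $p-1$ divides $q-1$, the coefficient of $\xi^{q-1}$ in $(1-\xi^{p-1})^{-1}$ is 1. Hence $\bar v\ne0$. ∎

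The second family of differentials is a form of Kudo's transgression theorem (compare [Ma]). We prove the version we need.

**Proposition 6.3.** *With $q=p^{i-1}$, the class $\beta^{-q(p-1)}\eta_i$ transgresses to $\varphi(s_i)$, up to a factor in $\mathbb F_p^\times$.*

*Proof.* Work $p$-locally and keep $d=2pq-2$. Let $M$ be the filtered spectrum with $M^t=S^{2q-1}$ for $0<t\le d$ and $M^t\simeq0$ otherwise. Then $\operatorname{gr}^0M=S^{2q}$ and $\operatorname{gr}^dM=S^{2q-1}$. Proposition 6.2 gives a map $M\to\mathcal T$ that sends these two spheres to unit multiples of $\beta^{-q}$ and $\eta_i$.

Write $\mathbb D_jM=(M^{\wedge j})_{h\Sigma_j}$. We obtain a map $\mathbb D_pM\to\mathcal T$. The graded pieces of its source are
$$\operatorname{gr}^{jd}\mathbb D_pM=\mathbb D_jS^{2q-1}\wedge\mathbb D_{p-j}S^{2q},\qquad0\le j\le p.$$
They have the following properties.

* For $j=0$, the piece is $2pq$-connective.
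* For $j=1$, it is $S^{2pq-1}$, and it maps to a unit multiple of $\beta^{-q(p-1)}\eta_i$.
* For $2\le j<p$, it is zero.
* For $j=p$, its lowest homotopy group is $H_{p-2}(\Sigma_p;\mathbb Z_{(p)}^{\rm sgn})=\mathbb Z/p$, in degree $2pq-2$.

The spectrum $(\mathbb D_pM)^0$ is contractible, so $(\mathbb D_pM)^d$ is $(2pq-1)$-connective. Consider the cofibre sequence
$$\mathbb D_pS^{2q-1}=(\mathbb D_pM)^{pd}\to(\mathbb D_pM)^d\to S^{2pq-1}.$$
Its boundary map must hit a generator of $\pi_{2pq-2}\mathbb D_pS^{2q-1}$. So $\beta^{-q(p-1)}\eta_i$ transgresses to the image of such a generator in $\pi_*\operatorname{gr}^{pd}\mathcal T$.

To identify this image, represent $\eta_i$ by a $G$-map $S^{2q-1}\to\Sigma^dHV\to\Sigma^dHE_d$. The first arrow generates $H^{2m+1}(G;V)$, where $m=(p-1)q-1$. The bottom homotopy group of $\mathbb D_p\Sigma^dHV$ is $\operatorname{Sym}^pV$, in degree $pd$. So the image is represented by
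$$S^{2pq-2}\to\mathbb D_pS^{2q-1}\to\mathbb D_p\Sigma^dHV\to\Sigma^{pd}H\mathcal S_p\to\Sigma^{pd}HE_{pd}.$$
By Lemma 2.1, the resulting class in $H^{2pm+2}(G;\mathcal S_p)$ is $c\,y\beta^{pm+1}$ for some $c\in\mathbb F_p$. It maps to $c\,\varphi(s_i)$.

To see that $c\ne0$, use the maps $V\to\mathbb F_p$ and $\mathcal S_p\to\mathbb F_p$ given by $z_j\mapsto1$. The generator of $H^{2m+1}(G;V)$ maps to $\tau\beta^m$, where $\tau$ generates $H^1(G;\mathbb F_p)$. By Steenrod's definition of the reduced powers, the bottom class of $\mathbb D_pS^{2q-1}$ gives, up to a unit, the Bockstein of $P^m(\tau\beta^m)=\tau\beta^{pm}$. This Bockstein is nonzero. ∎

Put $R_i=R/(s_1,\dots,s_{i-1})$, graded through $\varphi$, and put $r_i=2(p-1)(p^i-1)+1$.

**Theorem 6.4.** *For $1\le i\le k$,*
$$\mathcal E_{2p^i-1}=R_i[\beta^{\pm p^{i-1}}]\otimes\Lambda(\eta_i,\dots,\eta_k).$$
*All differentials are determined multiplicatively by*
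$$d_{2p^i-1}\big(\beta^{-p^{i-1}}\big)\doteq\eta_i,\qquad d_{r_i}\big(\beta^{-(p-1)p^{i-1}}\eta_i\big)\doteq\varphi(s_i).$$
*The page $\mathcal E_{r_k+1}$ is zero.*

*Proof.* The elements of $\varphi(R)$ and the $\eta_j$ are permanent cycles, and $\beta^{-1}$ survives to $\mathcal E_{2p-1}$. So Theorem 4.2 gives the formula for $i=1$.

Assume the formula for $i$, and put $b=\beta^{-p^{i-1}}$. Proposition 6.2 and the Leibniz rule give
$$\mathcal E_{2p^i}=R_i[b^{\pm p}]\otimes\Lambda(\eta_{i+1},\dots,\eta_k)\otimes\mathbb F_p\{1,\ b^{p-1}\eta_i\}.$$
By Proposition 6.2 for $i+1$, the class $b^p$ survives to $\mathcal E_{2p^{i+1}-1}$. We have $2p^i-1<r_i<2p^{i+1}-1$, so the next differential is the one in Proposition 6.3.

By Theorem 4.2, $s_i$ is a nonzerodivisor in $R_i$. Hence
$$\mathcal E_{r_i+1}=R_{i+1}[b^{\pm p}]\otimes\Lambda(\eta_{i+1},\dots,\eta_k),$$
and this page persists to $\mathcal E_{2p^{i+1}-1}$. For $i=k$ it is zero, since $s_k$ is a unit. ∎

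## 7. Proofs of Theorems A and C

**Proof of Theorem A.** By Corollary 5.4, $\Theta(E^{hG})$ divides $p^k$. Put $q=p^{k-1}$, and suppose that $q\gamma$ is $E^{hG}$-orientable.

Pull a Thom class back along $\lambda\colon BG\to\mathbb{CP}^\infty$. This gives a map $(S^{q\lambda-2q})_{hG}\to E^{hG}$, and hence a $G$-map $S^{q\lambda-2q}\to E$ with underlying class 1. That map lifts to $\tau_{\ge0}E$. Its restriction to $S^{-2q}$ gives a class in $\pi_{-2q}\mathcal T^0$ whose leading term is the Euler class $\beta^q$.

So $\beta^q$ is a permanent cycle. But Theorem 6.4 gives
$$d_{2p^k-1}(\beta^q)\doteq\beta^{2q}\eta_k\ne0.$$
This contradiction proves that $\Theta(E^{hG})=p^k$.

Now let $H$ have Sylow subgroup $G$. The Burnside element $[H/G]$ acts invertibly on the $p$-local $H$-spectrum $\mathbf b$. So the restriction $[U,\mathbf b]^H\to[U,\mathbf b]^G$ is injective. By (5) and its analogue for $H$, the orientation obstructions over $\mathbb{CP}^\infty$ and $BU$ have the same orders for $H$ as for $G$. ∎

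**Proof of Theorem C.** Apply Corollary 5.4 to the bundle $\rho$ over $BG$. As above, we obtain a $G$-map $S^{p^k\rho-2p^{k+1}}\to E$ whose underlying class is a unit. Its product with $N(u^{-p^k})$ is a unit in $\pi_{-2p^{k+1}}E^{hG}$.

Conversely, a unit in $\pi_tE^{hG}$ gives an invertible permanent cycle of bidegree $(0,t)$. We have $R_k=\mathbb F[u^{\pm1}]$, so on $\mathcal E_{2p^k-1}$ this cycle has the form $\varphi(cu^j)\beta^{lp^{k-1}}$ with $c\in\mathbb F^\times$. Its bidegree gives
$$t=2pj,\qquad(p-1)j+lp^{k-1}=0.$$
By Theorem 6.4, it is a cycle only if $p$ divides $l$. Then $p^k$ divides $j$, so $2p^{k+1}$ divides $t$. ∎

## References

* **[AF]** G. Almkvist and R. Fossum, *Decomposition of exterior and symmetric powers of indecomposable $\mathbb Z/p\mathbb Z$-modules in characteristic $p$ and relations to invariants*, Lecture Notes in Math. 641 (1978).
* **[AHR]** M. Ando, M. Hopkins and C. Rezk, *Multiplicative orientations of KO-theory and of the spectrum of topological modular forms*, preprint (2010).
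* **[BCSY]** T. Barthel, S. Carmeli, T. Schlank and L. Yanovski, *The chromatic Fourier transform*, arXiv:2210.12822.
* **[BC]** P. Bhattacharya and H. Chatham, *On the EO-orientability of vector bundles*, J. Topol. 15 (2022), 2017–2044.
* **[BZ]** P. Bhattacharya and F. Zou, *Equivariant orientation of vector bundles over disconnected base spaces*, arXiv:2303.10259.
* **[Ch]** H. Chatham, *An orientation map for height $p-1$ real E-theory*, Ph.D. thesis, MIT (2020).
* **[CHO]** H. Chatham, Y. Hu and M. Opie, *High-corank torsion in homotopy of unitary groups via topological modular forms and higher real K-theories*, arXiv:2608.19411.
* **[D+]** Z. Duan, M. Hill, G. Li, Y. Liu, X. D. Shi, G. Wang and Z. Xu, *Periodicity and finite complexity in higher real K-theories*, arXiv:2512.01161.
* **[HSW]** J. Hahn, A. Senger and D. Wilson, *Odd primary analogs of Real orientations*, arXiv:2009.12716.
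* **[HS]** J. Hahn and X. D. Shi, *Real orientations of Lubin–Tate spectra*, arXiv:1707.03413.
* **[HHR]** M. Hill, M. Hopkins and D. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).
* **[Ho]** M. Hovey, *Bousfield localization functors and Hopkins' chromatic splitting conjecture*, Contemp. Math. 181 (1995).
* **[HoS]** M. Hovey and N. Strickland, *Morava K-theories and localisation*, Mem. Amer. Math. Soc. 139 (1999), no. 666.
* **[Ku]** N. Kuhn, *A guide to telescopic functors*, Homology Homotopy Appl. 10 (2008).
* **[Ma]** J. P. May, *A general algebraic approach to Steenrod operations*, Lecture Notes in Math. 168 (1970).
* **[Na]** L. Nave, *The Smith–Toda complex $V((p+1)/2)$ does not exist*, Ann. of Math. 171 (2010).
* **[O]** OpenAI, *The Kervaire invariant problem at the prime three*, preprint (September 2026), github.com/openai/math.
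* **[Ra]** D. Ravenel, *Hiking in the Alps: $C_p$-fixed points of Lubin–Tate spectra*, lecture on joint work with M. Hill and M. Hopkins, Northwestern University (March 2023).
* **[Re]** C. Rezk, *The units of a ring spectrum and a logarithmic cohomology operation*, J. Amer. Math. Soc. 19 (2006).
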